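\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\CC{{\mathcal C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[Wigner measures and Lipschitz potentials]{Wigner measure propagation for Lipschitz potentials and general initial data: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much Sobolev regularity a Lipschitz potential on $\R^d$ needs for the Wigner measures of every bounded family of solutions of the Schr\"odinger equation to follow classical trajectories. The regularity $W^{1+s,p}$ is sufficient if and only if $sp\geq 2(d-1)/3$. In particular, a force of bounded variation is sufficient if and only if $d\leq 2$. Propagation persists when one adds any Lipschitz potential satisfying a geometric condition, which holds for conical, semiconvex and semialgebraic potentials. No transversality is assumed. For an arbitrary Lipschitz potential, the only obstruction is Bragg reflection.
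\end{abstract}

\maketitle

\section{Introduction}

Let $V:\R^d\to\R$ be locally Lipschitz, and let $\psi^\eps$ solve
\begin{equation}\label{eq:schro}
\left\{\begin{array}{l}
i\eps\partial_t\psi^\eps=-\frac{\eps^2}{2}\Delta\psi^\eps+V(x)\psi^\eps,\quad (t,x)\in\R\times\R^d,\\
\psi^\eps_{|t=0}=\psi^\eps_0 .
\end{array}\right.
\end{equation}
The evolution is defined by any self-adjoint extension of the Schr\"odinger operator from $\CC_0^\infty(\R^d)$. There is only one extension when
\begin{equation}\label{eq:lower}
V(x)\geq -C(1+|x|^2).
\end{equation}
Our only assumption on the data is that $(\psi_0^\eps)_{\eps>0}$ is bounded in $L^2(\R^d)$. The Wigner measures $\mu_t$ of $\psi^\eps(t)$ are the limit points, as $\eps\to0$, of the distributions
$$W^\eps(t,x,\xi)=(2\pi)^{-d}\int_{\R^d}\e^{i\xi\cdot v}\,\psi^\eps\Big(t,x-\frac{\eps v}{2}\Big)\overline{\psi^\eps}\Big(t,x+\frac{\eps v}{2}\Big)\,dv .$$
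They are finite positive measures on $\R^{2d}$ (see \cite{LP,GMMP}). The question is whether they obey the classical mechanics of the energy $E(x,\xi)=\frac12|\xi|^2+V(x)$.

\medskip

For $\CC^1$ potentials, the Liouville equation for $\mu_t$ goes back to Lions and Paul \cite{LP}; see \cite{BDL} for waves in $\CC^1$ metrics. Lipschitz potentials with $\nabla V\in BV_{\rm loc}$ were treated by Ambrosio, Figalli, Friesecke, Giannoulis and Paul \cite{AFFGP}, after averaging over the data, and in \cite{FLP} for suitable mixed states.

For individual data, Fermanian-Kammerer, G\'erard and Lasser \cite{FGL} considered the conical potentials
\begin{equation}\label{eq:conical}
V(x)=w(x)|g(x)|+V_0(x),
\end{equation}
where $w,g,V_0$ are smooth and $g=0$ is a system of equations of a submanifold $\Sigma$. They obtained the Liouville equation outside the tangent bundle $T\Sigma$, and propagation along the trajectories which avoid $T\Sigma$. Chabu \cite{Ch} completed the equation on $T\Sigma$ for these potentials. For the stationary problem, Galkowski and Wunsch \cite{GW} proved transversal propagation for $W^{1,1}$ potentials which are conormal to a hypersurface and need not be Lipschitz. In these three works the singularities lie on a smooth submanifold and the potential is smooth in the tangential directions. Here we keep arbitrary data and drop this structure.

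\medskip

We need three definitions. First, the generalized gradient $\partial V(x)$ of Clarke \cite{Cl} is the intersection, over all neighborhoods of $x$, of the closed convex hulls of the essential range of $\nabla V$ in the neighborhood. It is compact, convex and nonempty, and it reduces to $\nabla V(x)$ where $V$ is $\CC^1$.

Second, a {\it blow-up} of $V$ at $x$ is a locally uniform limit
$$U(y)=\lim_{j\to\infty}\frac{V(x_j+\eps_jy)-V(x_j)}{\eps_j},\qquad x_j\to x,\quad \eps_j\to0^+ .$$
Let $\Lambda_V(x)$ be the closure in $\R^d\setminus\{0\}$ of the union of the sets $\supp\widehat U\setminus\{0\}$, over all blow-ups at $x$. It describes the directions in which $V$ oscillates near $x$. We set $\Lambda_V=\{(x,k):k\in\Lambda_V(x)\}$. For the potentials of \cite{FGL}, $\Lambda_V$ is contained in the normal bundle of $\Sigma$.

Third, let $Z\subset\R^d\times(\R^d\setminus\{0\})$ be a Borel set which is invariant under $(x,k)\mapsto(x,\lambda k)$ for all $\lambda\neq0$. The set $\Lambda_V$ is of this type (Lemma~\ref{lem:blowup}). We call $Z$ {\it thin} if every $\CC^1$ curve $\gamma$ in $\R^d$ satisfies
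\begin{equation}\label{eq:thin}
(\gamma(r),\dot\gamma(r))\notin Z\quad\text{for almost every } r .
\end{equation}

Throughout the paper we write $V=V_1+V_2$, where $V_1$ and $V_2$ are real and locally Lipschitz and, for some $s\geq0$ and $1\leq p<\infty$,
\begin{equation}\label{eq:sobolev}
V_2\in W^{1+s,p}_{\rm loc}(\R^d),\qquad sp\geq\sigma_d:=\frac{2(d-1)}{3}.
\end{equation}
This is no restriction, since $V_2=0$ is allowed. From any sequence $\eps\to0$ one can extract a subsequence along which $W^\eps(t)\rightharpoonup\mu_t$ for every $t\in\R$, and the map $t\mapsto\mu_t$ is then weakly-$*$ continuous (Proposition~\ref{prop:existence}). Our results concern any such limit. We set $\mu=\mu_t\,dt$.

\begin{theorem}\label{theo:main}
Assume that $\Lambda_{V_1}$ is thin. Then there is a Borel map $F$ with $F(t,x,\xi)\in\partial V(x)$ such that
\begin{equation}\label{eq:liouville}
\partial_t\mu_t+\nabla_x\cdot(\xi\,\mu_t)-\nabla_\xi\cdot(F\mu_t)=0\quad\text{in }{\mathcal D}'(\R\times\R^{2d}).
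\end{equation}
\end{theorem}

\begin{remark}\label{rem:examples}
The functions $V_1$ for which $\Lambda_{V_1}$ is thin form a vector space. We check in Section~\ref{sec:examples} that it contains:
\begin{itemize}
\item the potentials \eqref{eq:conical} with $w,g,V_0$ of class $\CC^1$ and no condition on $dg$;
\item the path differentiable functions of \cite{BP}, and hence all $\CC^1$, semiconvex and semiconcave functions, and all locally Lipschitz functions which are semialgebraic or Whitney stratifiable;
\item the locally Lipschitz functions which are $\CC^1$ outside a closed set meeting every $\CC^1$ curve in a set of zero length.
\end{itemize}
As for $V_2$, condition \eqref{eq:sobolev} always holds if $d=1$. If $d=2$, it holds as soon as $\nabla V_2\in BV_{\rm loc}$, since $BV_{\rm loc}\subset W^{2/3,1}_{\rm loc}$.
\end{remark}

By a {\it trajectory} on $[0,T]$ we mean a Lipschitz map $t\mapsto(x_t,\xi_t)$ such that
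\begin{equation}\label{eq:traj}
\dot x_t=\xi_t,\qquad \dot\xi_t\in-\partial V(x_t)\ \text{ for a.e. }t,\qquad E(x_t,\xi_t)\ \text{ is constant}.
\end{equation}

\begin{theorem}\label{theo:propagation}
Assume that $\Lambda_{V_1}$ is thin and that \eqref{eq:lower} holds. For every $T>0$ there is a finite positive measure $\eta$ on the set of trajectories on $[0,T]$ whose image under the evaluation at time $t$ is $\mu_t$, for all $t\in[0,T]$.

Suppose moreover that $(\psi^\eps_0)$ has a unique Wigner measure $\mu_0$, and that at most one trajectory $t\mapsto\Phi^t(x,\xi)$ on $[0,T]$ starts from $\mu_0$-almost every $(x,\xi)$. Then $(\Phi^t)_*\mu_0$ is the unique Wigner measure of $(\psi^\eps(t))$ for all $t\in[0,T]$.
\end{theorem}

Trajectories which cross a conical singularity transversally are unique by \cite[Proposition 1.3]{FGL}, so that under \eqref{eq:lower} we recover \cite[Theorem 1.5]{FGL}. Without uniqueness, $\mu_0$ need not determine $\mu_t$, even for $V=-|x|$; see \cite{Ch}.

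\medskip

One might hope that Theorem~\ref{theo:main} holds for every Lipschitz potential, or at least in the class of \cite{AFFGP}. This is false. We say that a sequence of solutions is {\it reflected} if there are $T>0$ and two disjoint compact sets $K_\pm\subset\R^{2d}$ such that $K_+\cup K_-$ carries $\mu_t$ for all $t\in[0,T]$, while
$$\mu_0(K_-)=0<\mu_T(K_-).$$
Testing with a function equal to $1$ near $K_-$ and to $0$ near $K_+$, we see that \eqref{eq:liouville} then fails for every $F\in L^1_{\rm loc}(\mu)$.

\begin{theorem}\label{theo:counter}
Let $d\geq2$.

{\rm (i)} There is a bounded Lipschitz potential with a reflected sequence of solutions which is everywhere differentiable, is smooth outside a line, and belongs to $W^{1+s,p}_{\rm loc}(\R^d)$ for all $s\geq0$ and $1\leq p<\infty$ with $sp<\sigma_d$.

{\rm (ii)} Let $\gamma$ be an embedded $\CC^2$ arc parametrized by arc length, and let $K$ be a compact set of parameters of positive measure. There is a bounded Lipschitz potential with a reflected sequence of solutions which is $\CC^1$ outside $\gamma(K)$ and satisfies $\Lambda_V(\gamma(r))\subset\R\dot\gamma(r)$ for all $r\in K$.
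\end{theorem}

Theorem~\ref{theo:main} with $V_1=0$ and Theorem~\ref{theo:counter}(i) give the exact threshold, endpoint included.

\begin{corollary}\label{cor:threshold}
Let $s\geq0$ and $1\leq p<\infty$. The conclusion of Theorem~\ref{theo:main} holds for all Lipschitz $V\in W^{1+s,p}_{\rm loc}(\R^d)$ and all bounded data if and only if $sp\geq 2(d-1)/3$. It holds for all Lipschitz $V$ with $\nabla V\in BV_{\rm loc}$ and all bounded data if and only if $d\leq2$.
\end{corollary}

In particular, for $d\geq3$ the result of \cite{AFFGP} does not extend to arbitrary individual data.

\begin{remark}
By Theorem~\ref{theo:counter}(ii), the geometric condition is sharp up to the regularity of the curves. If $Z$ is thin, every potential with $\Lambda_V\subset Z$ satisfies \eqref{eq:liouville}. If $d\geq 2$ and \eqref{eq:thin} fails for one $\CC^2$ curve, some potential with $\Lambda_V\subset Z$ does not. We do not settle the case where \eqref{eq:thin} holds for all $\CC^2$ curves and fails for some $\CC^1$ curve.
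\end{remark}

In both counterexamples, the potential oscillates at the wavelength of the solution and couples two waves of the same energy. Our last result says that, for any Lipschitz potential, this is the only way in which the Liouville equation can fail. We disintegrate $\mu$ with respect to its projection $m$ on the variables $(t,x)$:
$$\mu=\mu_{t,x}(d\xi)\,m(dt,dx).$$

\begin{theorem}\label{theo:bragg}
Make no assumption on $\Lambda_{V_1}$. Let $\Omega\subset\R\times\R^{2d}$ be an open set such that, for $m$-almost every $(t,x)$, there is no pair $\xi,\xi'\in\supp\mu_{t,x}$ with
\begin{equation}\label{eq:bragg}
(t,x,\xi)\in\Omega,\qquad|\xi|=|\xi'|,\qquad\xi-\xi'\in\Lambda_{V_1}(x).
\end{equation}
Then the equation in \eqref{eq:liouville} holds in ${\mathcal D}'(\Omega)$, for some Borel map $F(t,x,\xi)\in\partial V(x)$.
\end{theorem}

As a consequence, \cite[Theorem 1.1]{FGL} holds whatever the form of the singularity.

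\begin{corollary}\label{cor:FGL}
Let $V$ be locally Lipschitz, and $\CC^1$ outside a closed $\CC^1$ submanifold $\Sigma$. Set $S^*=\{(x,\xi):x\in\Sigma,\ \xi\notin T_x\Sigma\}$. Then $\mu_t(S^*)=0$ for almost every $t$, and the equation in \eqref{eq:liouville} holds with $F=\nabla V$ outside $\R\times T\Sigma$.
\end{corollary}

The proofs do not use two-microlocal measures. We show, in the spirit of compensated compactness, that the oscillations of $V$ at scale $\eps$ act only through the pairs \eqref{eq:bragg}. Two known results then do the rest. The decomposability bundle of Alberti and Marchese \cite{AM} turns such pairs into curves tangent to $\Lambda_{V_1}$. The spectral cluster estimate of Smith \cite{Sm} prevents the solution from concentrating where $V_2$ oscillates.

\medskip

{\bf Organization of the paper}: Section~\ref{sec:scheme} reduces Theorem~\ref{theo:main}, Theorem~\ref{theo:bragg} and Corollary~\ref{cor:FGL} to three propositions. These are proved in Sections~\ref{sec:existence}, \ref{sec:transport} and~\ref{sec:thin}, and a non-concentration lemma is proved in Section~\ref{sec:lemma}. Theorem~\ref{theo:propagation} is proved in Section~\ref{sec:propagation} and Theorem~\ref{theo:counter} in Section~\ref{sec:counter}.

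\section{Scheme of the proof of Theorem~\ref{theo:main}}\label{sec:scheme}

We work in space-time, with
$$n=d+1,\qquad z=(t,x),\qquad\zeta=(\tau,\xi),\qquad D=-i\nabla_z .$$
Equation \eqref{eq:schro} gives $P\psi^\eps=0$ in the sense of distributions, where $P=\eps D_t+\frac12|\eps D_x|^2+V$. Let $\widetilde\mu$ and $\widetilde\mu_z$ be the lifts of $\mu$ and $\mu_{t,x}$ to the set $\{\tau=-E(x,\xi)\}$, and write $\langle f\rangle_z=\int f(\zeta)\,\widetilde\mu_z(d\zeta)$.

We localize as follows. Let $O\subset\R^n$ be an open ball, let $\theta_0\in\CC_0^\infty(\R^n)$ be equal to $1$ near $\overline O$, and set
$$u=\theta_0\psi^\eps,\qquad u_f=f(\eps D)u .$$
The dependence on $\eps$ is left implicit. When we work on $O$, we multiply $V_1$ and $V_2$ by a cut-off function equal to $1$ near the spatial projection of $\supp\theta_0$. This does not change $Pu$, nor $\partial V$ and $\Lambda_{V_1}$ above $O$. We may therefore assume that $V_1$ and $V_2$ are compactly supported and that $V_2\in W^{1+s,p}(\R^d)$.

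\subsection{First step, existence of the measure}

\begin{proposition}\label{prop:existence}
Every sequence $\eps\to0$ has a subsequence along which $W^\eps(t)\rightharpoonup\mu_t$ for all $t$. Along any such subsequence, $t\mapsto\mu_t$ is weakly-$*$ continuous and, for $f,g\in\CC_0^\infty(\R^n)$,
\begin{equation}\label{eq:products}
u_f\overline{u_g}\,dz\rightharpoonup\langle f\overline g\rangle_z\,m\quad\text{as measures on }O .
\end{equation}
Moreover,
\begin{equation}\label{eq:balance}
\partial_t|u_f|^2+\nabla_x\cdot\re\big(\overline{u_f}\,u_{\xi f}\big)=2\re\Big(\overline{u_f}\,\Big(\frac i\eps[V,f(\eps D)]u+ir_f\Big)\Big),
\end{equation}
where $r_f\to0$ in $L^2(O)$, and the right-hand side is bounded in $L^1(\R^n)$.
\end{proposition}

\subsection{Second step, the transport equation}

We keep the variable $\tau$ in the equation, because it will give the conservation of energy.

\begin{proposition}\label{prop:transport}
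Let $\Omega$ be as in Theorem~\ref{theo:bragg}, and let $\widetilde\Omega=\{(z,\zeta):(t,x,\xi)\in\Omega\}$. There is a Borel map $F(t,x,\xi)\in\partial V(x)$ such that
\begin{equation}\label{eq:lifted}
\forall a\in\CC_0^\infty(\widetilde\Omega),\qquad\int\big(\partial_ta+\xi\cdot\nabla_xa-F\cdot\nabla_\xi a\big)\,d\widetilde\mu=0 .
\end{equation}
\end{proposition}

\subsection{Third step, the measure above thin sets}

\begin{proposition}\label{prop:thin}
Let $Z$ be thin. For $m$-almost every $(t,x)$, the linear span of $\supp\mu_{t,x}$ contains no vector $k$ with $(x,k)\in Z$.
\end{proposition}

\subsection{Conclusion}

On $\supp\widetilde\mu$, the variable $\tau$ is bounded when $(x,\xi)$ is bounded. Hence \eqref{eq:lifted} applies to $a\in\CC_0^\infty(\Omega)$, which proves Theorem~\ref{theo:bragg}.

If $\Lambda_{V_1}$ is thin, Proposition~\ref{prop:thin} excludes $\xi-\xi'\in\Lambda_{V_1}(x)$ for $m$-almost every $(t,x)$. We can then take $\Omega=\R\times\R^{2d}$, and Theorem~\ref{theo:main} follows.

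In Corollary~\ref{cor:FGL}, the set $S^*$ is thin, since a $\CC^1$ curve $\gamma$ is tangent to $\Sigma$ at every non-isolated point of $\gamma^{-1}(\Sigma)$. By Proposition~\ref{prop:thin}, $\supp\mu_{t,x}\subset T_x\Sigma$ for $m$-almost every $(t,x)\in\R\times\Sigma$, so that $\mu(\R\times S^*)=0$. For $x\notin\Sigma$ the blow-ups are linear, $\Lambda_V(x)$ is empty and $\partial V(x)=\{\nabla V(x)\}$. Thus Theorem~\ref{theo:bragg} applies with $V_1=V$ and $\Omega=\R\times(\R^{2d}\setminus T\Sigma)$, and the corollary follows.

\section{Existence of the measure}\label{sec:existence}

We use the following standard facts on Wigner measures of vector-valued families; see \cite[Section 1]{GMMP}. If $u^\eps$ and $v^\eps$ are bounded in $L^2(\R^n)$, then after extraction there is a complex measure $\nu_{v,u}$ on $\R^{2n}$ such that
\begin{equation}\label{eq:joint}
\int\theta\,f(\eps D)v^\eps\,\overline{g(\eps D)u^\eps}\,dz\longrightarrow\int\theta(z)f(\zeta)\overline{g(\zeta)}\,d\nu_{v,u}
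\end{equation}
for all continuous compactly supported $\theta$ and all $f,g\in\CC_0^\infty$. The measure $\nu_{u,u}$ is the Wigner measure of $u^\eps$, and $\nu_{v,u}$ is absolutely continuous with respect to it.

\begin{lemma}\label{lem:commutator}
Let $U$ be bounded and Lipschitz, and let $f\in\CC_0^\infty$. In the operator norm of $L^2$,
\begin{align*}
\big\|[U,f(\eps D)]\big\|&\leq C_f\,\eps\|\nabla U\|_\infty,\\
\Big\|\frac i\eps[U,f(\eps D)]+\nabla U\cdot(\nabla f)(\eps D)\Big\|&\leq C_f\,\eps\|\nabla^2U\|_\infty .
\end{align*}
\end{lemma}

\begin{proof}
With $\check f$ the inverse Fourier transform of $f$, we have
$$[U,f(\eps D)]v(z)=\int\check f(y)\big(U(z)-U(z-\eps y)\big)v(z-\eps y)\,dy .$$
The inverse Fourier transform of $\nabla f$ is $-iy\check f$. Both bounds follow from Taylor's formula and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
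We have
\begin{equation}\label{eq:Pu}
\eps^{-1}Pu=(D_t\theta_0)\psi^\eps-\eps\nabla_x\cdot(\psi^\eps\nabla_x\theta_0)+\frac\eps2(\Delta_x\theta_0)\psi^\eps .
\end{equation}
Hence $r_f:=\eps^{-1}f(\eps D)Pu$ is bounded in $L^2(\R^n)$. It tends to $0$ in $L^2(O)$ because $\nabla\theta_0$ vanishes near $\overline O$. By Lemma~\ref{lem:commutator},
\begin{equation}\label{eq:Puf}
Pu_f=[V,f(\eps D)]u+\eps r_f={\mathcal O}(\eps)\quad\text{in }L^2(\R^n).
\end{equation}
Multiplying by $2i\overline{u_f}/\eps$ and taking real parts gives \eqref{eq:balance} and the $L^1$ bound.

The same computation applies to $f=f(\xi)\in\CC_0^\infty(\R^d)$, with bounds in $L^2(\R^d)$ which are uniform in $t$. So for $\theta\in\CC_0^\infty(\R^d)$, the functions $t\mapsto\int\theta|u_f(t)|^2dx$ are uniformly Lipschitz. When $\{t\}\times\supp\theta\subset O$, they differ from $\langle W^\eps(t),\theta|f|^2\rangle$ by ${\mathcal O}(\eps)$. The functions $\theta|f|^2$ span a dense subspace of $\CC_0^\infty(\R^{2d})$, and $O$ is arbitrary. Ascoli's theorem and a diagonal extraction give the subsequence and the continuity of $\mu_t$.

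Let $\nu$ be a Wigner measure of $u$ in $\R^n$. To get \eqref{eq:products}, we show that $\nu=\widetilde\mu$ above $O$. For $f=f(\xi)$, \eqref{eq:Puf} shows that $\eps D_tu_f$ is bounded in $L^2$, so that $u_f$ loses no mass at $\tau=\infty$. Therefore, for $\theta\in\CC_0^\infty(O)$,
$$\int\theta|f|^2d\nu=\lim_{\eps\to0}\int\theta|u_f|^2dz=\int\theta|f|^2d\mu .$$
Thus $\nu$ projects onto $\mu$. Next, for $f\in\CC_0^\infty(\R^n)$ we pair \eqref{eq:Puf} with $\theta u_f$. Since $V$ is continuous, \eqref{eq:joint} gives $\int\theta|f|^2(\tau+E)\,d\nu=0$. Hence $\nu$ is carried by $\{\tau=-E\}$ above $O$, and it equals $\widetilde\mu$ there.
\end{proof}

\section{The transport equation}\label{sec:transport}

In this section we prove Proposition~\ref{prop:transport}. It is enough to find $F$ above each ball $O$. Indeed, $\partial V(x)$ is convex and $\nabla_\xi$ commutes with functions of $z$, so the local fields can be glued by a partition of unity in $z$. It is also enough to have $F\in\partial V(x)$ almost everywhere, since on a null set we may replace $F$ by the element of least norm of $\partial V(x)$.

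\subsection{Blow-ups and oscillations}

For $\chi\in\CC_0^\infty(\R^d\setminus\{0\})$ and a Lipschitz function $V$, set
\begin{equation}\label{eq:Q}
Q^\eps_\chi V(x)=\frac1\eps\chi(\eps D_x)V(x)=\int\check\chi(y)\,\frac{V(x-\eps y)-V(x)}{\eps}\,dy .
\end{equation}
Then
\begin{equation}\label{eq:Qbound}
\|Q_\chi^\eps V\|_\infty\leq\|\nabla V\|_\infty\,\big\||y|\check\chi\big\|_{L^1}.
\end{equation}
We also introduce the upper semicontinuous function
$$M_\chi V(x)=\limsup_{(x',\eps)\to(x,0^+)}|Q^\eps_\chi V(x')| .$$

\begin{lemma}\label{lem:blowup}
If $\supp\chi\cap\Lambda_V(x)=\emptyset$, then $M_\chi V(x)=0$. The set $\Lambda_V$ is Borel and invariant under $(x,k)\mapsto(x,\lambda k)$, $\lambda\neq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, Ascoli's theorem and dominated convergence, $M_\chi V(x)$ is the supremum of $|\chi(D)U(0)|$ over the blow-ups $U$ at $x$. This gives the first assertion.

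If $U$ is a blow-up at $x$, so is $U(y+\cdot)-U(y)$. Hence $M_\chi V(x)=0$ implies $\chi\widehat U=0$ for all blow-ups, and therefore $\chi=0$ on $\Lambda_V(x)$. Choose $\chi_j$ so that the sets $\{\chi_j\neq0\}$ are the rational balls whose closure avoids $0$. The complement of $\Lambda_V$ is then the Borel set $\bigcup_j\{M_{\chi_j}V=0\}\times\{\chi_j\neq0\}$.

Finally, the blow-ups are real, and $U(\lambda\cdot)/\lambda$ is a blow-up for $\lambda>0$. This gives the invariance.
\end{proof}

We call $(\theta,g)$ {\it admissible} if $\theta\in\CC_0^\infty(O)$ and $g\in\CC_0^\infty(\R^n)$ are real and $\supp\theta\times\supp g\subset\widetilde\Omega$. The main point of the proof is the following.

\begin{lemma}\label{lem:key}
Let $(\theta,g)$ be admissible, $f\in\CC_0^\infty(\R^n)$ and $\chi\in\CC_0^\infty(\R^d\setminus\{0\})$. Then
$$\int\theta\,(Q_\chi^\eps V)\,u_f\overline{u_g}\,dz\longrightarrow0 .$$
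\end{lemma}

We treat $V_1$ and $V_2$ in the next two subsections. In both we use a simple observation: a bounded family in $L^1(\R^n)$ whose Fourier transforms vanish on a ball $\{|\zeta|<c/\eps\}$ tends weakly to $0$ as measures.

\subsection{The Bragg condition}

We prove Lemma~\ref{lem:key} with $V_1$ in place of $V$. For each $l\in\N$, use a partition of unity to write $f=\sum_jf_{l,j}$ and $g=\sum_jg_{l,j}$. The sums are finite, and the terms have supports of diameter at most $2^{-l}$, contained in $\supp f$ and $\supp g$ respectively. For $\iota=(l,j,j')$, consider the compact set
$$K_\iota=\{k\in\R^d:\ (0,k)\in\supp g_{l,j'}-\supp f_{l,j}\}.$$
Let $\chi_\iota$ be the product of $\chi$ with a smooth function which equals $1$ near $K_\iota$ and is supported within distance $2^{-l}$ of $K_\iota$. We take $\chi_\iota=0$ if $K_\iota$ is empty.

The Fourier transform of $(Q^\eps_{\chi-\chi_\iota}V_1)\,u_{f_{l,j}}\overline{u_{g_{l,j'}}}$ is supported in
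$$\eps^{-1}\big(\{0\}\times\supp(\chi-\chi_\iota)+\supp f_{l,j}-\supp g_{l,j'}\big).$$
The compact set in parentheses does not contain $0$, so this product tends weakly to $0$. After extraction, for every $\iota$, the two families
$$(Q^\eps_{\chi}V_1)\,u_{f_{l,j}}\overline{u_{g_{l,j'}}}\qquad\text{and}\qquad(Q^\eps_{\chi_\iota}V_1)\,u_{f_{l,j}}\overline{u_{g_{l,j'}}}$$
therefore converge to the same measure on $O$. For every $c>0$, the second one is bounded in modulus by
$$\tfrac12|Q^\eps_{\chi_\iota}V_1|\,\big(c\,|u_{f_{l,j}}|^2+c^{-1}|u_{g_{l,j'}}|^2\big).$$
By \eqref{eq:products}, the limit has the form $B_\iota m$. Applying this bound on rational balls and for rational $c$, and taking the infimum, we obtain for $m$-almost every $z\in O$
\begin{equation}\label{eq:Bbound}
|B_\iota(z)|\leq M_{\chi_\iota}V_1(x)\,\langle|f_{l,j}|^2\rangle_z^{1/2}\,\langle|g_{l,j'}|^2\rangle_z^{1/2}.
\end{equation}
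By summation, $(Q^\eps_\chi V_1)u_f\overline{u_g}\rightharpoonup Bm$, where for each $l$
\begin{equation}\label{eq:Bsum}
B=\sum_{j,j'}B_{(l,j,j')}\qquad m\text{-almost everywhere}.
\end{equation}

Let $z\in\supp\theta$ be a point where the countably many relations \eqref{eq:Bbound} and \eqref{eq:Bsum} hold, and suppose that $B(z)\neq0$. For each $l$ there are $j,j'$ for which none of the three factors in \eqref{eq:Bbound} vanishes. By Lemma~\ref{lem:blowup}, there are then points
$$\zeta_l\in\supp\widetilde\mu_z\cap\supp g,\qquad\zeta'_l\in\supp\widetilde\mu_z\cap\supp f,\qquad k_l\in\Lambda_{V_1}(x)\cap\supp\chi$$
with $|\zeta_l-\zeta_l'-(0,k_l)|\leq3\cdot2^{-l}$. These three sets are compact, so they contain points $\zeta,\zeta',k$ with $\zeta-\zeta'=(0,k)$. Since $\tau=-E(x,\xi)$ on $\supp\widetilde\mu_z$, the equality $\tau=\tau'$ means $|\xi|=|\xi'|$. Thus $\xi,\xi'$ satisfy \eqref{eq:bragg}.

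By assumption, such points $z$ form an $m$-null set. Hence $\theta B=0$ almost everywhere. This holds for every extraction, which proves the claim.

\subsection{The Sobolev part}

The next lemma is proved in Section~\ref{sec:lemma}.

\begin{lemma}\label{lem:nonconc}
Let $f\in\CC_0^\infty(\R^n)$ be supported in $\{\xi\neq0\}$, and let $A_\eps\subset\R^d$ be Borel sets with $|A_\eps|=o(\eps^{\sigma_d})$. Then $\|u_f\|_{L^2(\R\times A_\eps)}\to0$.
\end{lemma}

The embedding $W^{1+s,p}\subset B^{1+s}_{p,\infty}$ gives $\|Q_\chi^\eps V_2\|_{L^p}\leq C\eps^s\|V_2\|_{W^{1+s,p}}$. Since $\CC_0^\infty$ is dense in $W^{1+s,p}$, this improves to $\|Q_\chi^\eps V_2\|_{L^p}=o(\eps^s)$. For fixed $\delta>0$, the set $A_\eps=\{|Q^\eps_\chi V_2|>\delta\}$ therefore has measure $o(\eps^{sp})$, which is $o(\eps^{\sigma_d})$. We have
$$\|(Q_\chi^\eps V_2)u_f\|_{L^2}\leq\delta\|u_f\|_{L^2}+C\|u_f\|_{L^2(\R\times A_\eps)}.$$
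As $\delta$ is arbitrary, Lemma~\ref{lem:nonconc} yields
\begin{equation}\label{eq:V2}
\|(Q_\chi^\eps V_2)u_f\|_{L^2}\to0\qquad\text{if }\supp f\subset\{\xi\neq0\}.
\end{equation}

For general $f$ and $g$, choose $c>0$ with $\supp\chi\subset\{|k|\geq3c\}$. Write $f=f_0+f_1$ and $g=g_0+g_1$, where $f_0,g_0$ are supported in $\{|\xi|\leq c\}$ and $f_1,g_1$ in $\{\xi\neq0\}$. The product $(Q^\eps_\chi V_2)u_{f_0}\overline{u_{g_0}}$ tends weakly to $0$ because of its Fourier support. The three other products tend to $0$ in $L^1$ by \eqref{eq:V2}. This completes the proof of Lemma~\ref{lem:key}.

\subsection{The smooth part}

Let $(\theta,g)$ be admissible and set
$$I^\eps(U)=\int\theta\,\overline{u_g}\,[U,g(\eps D)]u\,dz,\qquad\text{so that}\quad|I^\eps(U)|\leq C\|U\|_\infty .$$
Take $U=Q^\eps_\chi V$, and choose $f\in\CC_0^\infty$ equal to $1$ near $\supp g-\{0\}\times\supp\chi$. Then $g(\eps D)(Uu)=g(\eps D)(Uu_f)$. Since $[\theta,g(\eps D)]={\mathcal O}(\eps)$, Lemma~\ref{lem:key} gives
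\begin{equation}\label{eq:Izero}
I^\eps(U)=\int\theta\,U\big(|u_g|^2-u_f\overline{u_{g^2}}\big)\,dz+{\mathcal O}(\eps)\longrightarrow0 .
\end{equation}

For $R\geq1$, let $V^{\eps,R}=\e^{-R^2|\eps D_x|^2/2}V$ be the Gaussian average of $V$ at scale $R\eps$. If $\sum_{j\in\Z}\phi(2^{-j}k)=1$ is a dyadic partition of unity of $\R^d\setminus\{0\}$, then
$$\frac{V-V^{\eps,R}}{\eps}=\sum_{j\in\Z}Q^\eps_{\chi_j}V,\qquad\chi_j(k)=\big(1-\e^{-R^2|k|^2/2}\big)\phi(2^{-j}k).$$
By scaling, $\||y|\check\chi_j\|_{L^1}\leq C_R2^{-j}\min(1,4^j)$. In view of \eqref{eq:Qbound}, the series converges in $L^\infty$, uniformly in $\eps$. So \eqref{eq:Izero} implies, for fixed $R$,
\begin{equation}\label{eq:rough}
I^\eps\big((V-V^{\eps,R})/\eps\big)\longrightarrow0 .
\end{equation}

By polarization, the functions $\theta g^2$ with $(\theta,g)$ admissible span a dense subspace of $\CC_0^\infty(\widetilde\Omega\cap(O\times\R^n))$. Fix a countable family of admissible pairs with the same property. By a diagonal argument, there is $R_\eps\to\infty$ with $\eps R_\eps\to0$ such that \eqref{eq:rough} holds with $R=R_\eps$ for every pair of this family. The fields $b^\eps=\nabla V^{\eps,R_\eps}$ satisfy
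$$\|b^\eps\|_\infty\leq\|\nabla V\|_\infty,\qquad\eps\|\nabla b^\eps\|_\infty\leq C/R_\eps\to0 .$$
We apply \eqref{eq:joint} to $b^\eps u$ and $u$. By Lemma~\ref{lem:commutator}, $[b^\eps,f(\eps D)]\to0$. So after extraction there is a density $F$ such that, for all $\theta\in\CC_0^\infty(O)$ and $f,g\in\CC_0^\infty(\R^n)$,
\begin{equation}\label{eq:defF}
\int\theta\,b^\eps u_f\overline{u_g}\,dz\longrightarrow\int\theta f\overline g\,F\,d\widetilde\mu .
\end{equation}
Since $\widetilde\mu$ is carried by a graph, $F$ is a function of $(t,x,\xi)$. Taking $f=g$ shows that $F$ is real.

Suppose that $e\cdot\nabla V\leq c$ almost everywhere in an open ball of $\R^d$. Then $e\cdot b^\eps\leq c+o(1)$ locally uniformly in this ball, because $\eps R_\eps\to0$. Taking $f=g$ and $\theta\geq0$ in \eqref{eq:defF}, we get $e\cdot F\leq c$ almost everywhere above the ball. Letting the ball, $e$ and $c$ range over rational values, we conclude that $F\in\partial V(x)$ almost everywhere.

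Finally, let $(\theta,g)$ belong to the countable family. By \eqref{eq:rough}, Lemma~\ref{lem:commutator} and \eqref{eq:defF},
$$2\re\,\frac i\eps I^\eps(V)=-2\re\int\theta\,\overline{u_g}\;b^\eps\cdot u_{\nabla_\xi g}\,dz+o(1)\longrightarrow-\int\theta\,F\cdot\nabla_\xi(g^2)\,d\widetilde\mu .$$
By \eqref{eq:balance} and \eqref{eq:products}, the same quantity tends to $-\int(\partial_t\theta+\xi\cdot\nabla_x\theta)g^2\,d\widetilde\mu$. This is \eqref{eq:lifted} for $a=\theta g^2$, and Proposition~\ref{prop:transport} follows by density.

\section{Proof of Lemma~\ref{lem:nonconc}}\label{sec:lemma}

Set
$$q=\frac{2(d+1)}{d-1}\quad(q=\infty\text{ if }d=1),\qquad\alpha=\frac{\sigma_d}{d+1}.$$
We use the following case of a theorem of Smith \cite{Sm}; see also \cite[Section 1]{KST}. Let $d\geq2$ and let $\rho$ be a positive Lipschitz function on the flat torus ${\mathbb T}^d$. Let $\Pi_j$ be the spectral projector of $\sqrt{-\rho^{-1}\Delta}$, in $L^2(\rho\,dx)$, on the interval $[j,j+1)$. Then
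\begin{equation}\label{eq:smith}
\|\Pi_jv\|_{L^q}\leq C_\rho(1+j)^{\alpha}\|v\|_{L^2},\qquad j\in\N .
\end{equation}
We need a version for approximate solutions which is uniform in $\rho$.

\begin{lemma}\label{lem:stationary}
For every $L\geq1$ there is $C>0$ such that, for every $L$-Lipschitz function $\rho:\R^d\to[L^{-1},L]$, every $\lambda\geq1$ and every $v\in H^2(\R^d)$,
\begin{equation}\label{eq:quasimode}
\|v\|_{L^q}\leq C\lambda^\alpha N(v),\qquad N(v):=\|v\|_{L^2}+\lambda^{-1}\|(\Delta+\lambda^2\rho)v\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
An integration by parts gives $\|\nabla v\|_{L^2}\leq C\lambda N(v)$. If $d=1$, the derivative of $\lambda^{-2}|v'|^2+\rho|v|^2$ is
$$\rho'|v|^2+2\lambda^{-2}\re\big((v''+\lambda^2\rho v)\overline{v'}\big).$$
Its $L^1$ norm is at most $CN(v)^2$, and \eqref{eq:quasimode} follows.

Let $d\geq2$. Consider first a fixed $\rho$ on the torus, and $\lambda\geq\lambda_0>0$. With $c_j=1+|j^2-\lambda^2|/\lambda$, the spectral theorem gives $\sum_jc_j^2\|\Pi_jv\|_{L^2}^2\leq CN(v)^2$. By \eqref{eq:smith} and the Cauchy--Schwarz inequality,
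$$\|v\|_{L^q}\leq C\Big(\sum_j(1+j)^{2\alpha}c_j^{-2}\Big)^{1/2}N(v)\leq C_{\rho,\lambda_0}\lambda^\alpha N(v).$$
Here we used $c_j\geq1+|j-\lambda|$ for $j\leq2\lambda$, $c_j\geq j^2/(2\lambda)$ for $j>2\lambda$, and $\alpha<1$.

Suppose now that the lemma fails for some $L$. Given $r>0$, take a partition of unity $(\phi_i)$ made of lattice translates of one function supported in a ball of radius $r$. Then
$$\|v\|_{L^q}^2\leq C_r\sum_i\|\phi_iv\|_{L^q}^2,\qquad\sum_iN(\phi_iv)^2\leq C_rN(v)^2 .$$
So for every $r$, the lemma already fails for functions supported in balls of radius $r$.

Choose disjoint balls $B(x_j,2r_j)$ in the torus. After translation, there are $\rho_j$, $\lambda_j$ and functions $v_j$ supported in $B(x_j,r_j)$ for which the ratio of $\|v_j\|_{L^q}$ to $\lambda_j^\alpha N(v_j)$ tends to infinity. We divide $\rho_j$ by $\rho_j(x_j)$ and multiply $\lambda_j^2$ by the same number. This changes the ratio by a bounded factor, and now $\rho_j(x_j)=1$ and $\lambda_j\geq L^{-1/2}$. Let $0\leq\phi\leq1$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. The function
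$$\rho=1+\sum_j\phi\Big(\frac{x-x_j}{r_j}\Big)(\rho_j-1)$$
is positive and Lipschitz on the torus, and equals $\rho_j$ on $\supp v_j$. This contradicts the estimate for fixed $\rho$.
\end{proof}

Since $1-2/q=2/(d+1)$, H\"older's inequality and \eqref{eq:quasimode} give
\begin{equation}\label{eq:smallsets}
\|v\|_{L^2(A)}\leq C\big(\lambda^{\sigma_d}|A|\big)^{1/(d+1)}N(v)\qquad\text{for all Borel sets }A\subset\R^d .
\end{equation}

We can now prove Lemma~\ref{lem:nonconc}. Choose $\delta,K>0$ such that $4\delta\leq|\xi|^2/2\leq K$ on $\supp f$. By a finite partition of unity, we may replace $u$ by $\theta_1\psi^\eps$, where $\theta_1\in\CC_0^\infty(\R^n)$ and $|V-c|\leq\delta$ on $\supp\theta_1$ for some constant $c$. Let $\widetilde V$ be the truncation of $V$ between $c-\delta$ and $c+\delta$. It is Lipschitz and equals $V$ on $\supp\theta_1$. As in \eqref{eq:Pu} and \eqref{eq:Puf}, the function $v=f(\eps D)(\theta_1\psi^\eps)$ satisfies
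$$\big(\eps D_t+\tfrac12|\eps D_x|^2+\widetilde V\big)v=\eps r,$$
with $v$ and $r$ bounded in $L^2(\R^n)$.

Apply the unitary Fourier transform in $t$ which turns $\eps D_t$ into multiplication by $\tau$, and put $\omega=-\tau-c$. Then
$$\big(\tfrac12|\eps D_x|^2-\omega+(\widetilde V-c)\big)\widehat v(\tau)=\eps\,\widehat r(\tau).$$
If $\omega\notin[2\delta,K+2\delta]$, we have $||\xi|^2/2-\omega|\geq2\delta$ on $\supp f$, and hence $\delta\|\widehat v(\tau)\|_{L^2}\leq\eps\|\widehat r(\tau)\|_{L^2}$. If $\omega\in[2\delta,K+2\delta]$, the function $\rho=2(\omega+c-\widetilde V)$ is uniformly Lipschitz with values in $[2\delta,2K+6\delta]$. Then \eqref{eq:smallsets} with $\lambda=1/\eps$ gives
$$\|\widehat v(\tau)\|_{L^2(A_\eps)}\leq C\big(\eps^{-\sigma_d}|A_\eps|\big)^{1/(d+1)}\big(\|\widehat v(\tau)\|_{L^2}+2\|\widehat r(\tau)\|_{L^2}\big).$$
Squaring and integrating in $\tau$, we obtain
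$$\|v\|_{L^2(\R\times A_\eps)}\leq C\eps+C\big(\eps^{-\sigma_d}|A_\eps|\big)^{1/(d+1)}\longrightarrow0 .$$
This proves Lemma~\ref{lem:nonconc}.

\section{Thin sets}\label{sec:thin}

\subsection{Proof of Proposition~\ref{prop:thin}}

A normal $1$-current in $\R^n$ is a finite $\R^n$-valued measure whose divergence is a finite measure. We use two results of Alberti and Marchese \cite[Corollary 6.5 and Theorem 5.5]{AM}. The second is a form of Smirnov's decomposition.
\begin{itemize}
\item[(a)] For every finite positive measure $m$ on $\R^n$ there is a Borel field of linear subspaces ${\mathcal T}(z)\subset\R^n$, the decomposability bundle, with the following property. A field $X\in L^1(m;\R^n)$ satisfies $X(z)\in{\mathcal T}(z)$ almost everywhere if and only if $Xm+J^{\rm sing}$ is a normal $1$-current for some measure $J^{\rm sing}$ which is singular with respect to $m$.
\item[(b)] If $J$ is a normal $1$-current, then $|J|$ is an integral of length measures of $1$-rectifiable sets, whose tangent lines are directed almost everywhere by $dJ/d|J|$.
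\end{itemize}

We apply (a) to the restriction of $m$ to $O$. By Proposition~\ref{prop:existence}, for real $\theta\in\CC_0^\infty(O)$ and $f\in\CC_0^\infty(\R^n)$, the measure $\theta\,\langle(1,\xi)f^2\rangle_z\,m$ is a normal $1$-current. Choose countably many $f$ so that the sets $\{f\neq0\}$ are the rational balls. For almost every $z\in O$, all the corresponding vectors $\langle(1,\xi)f^2\rangle_z$ belong to ${\mathcal T}(z)$. Dividing by $\langle f^2\rangle_z$ and shrinking the ball to a point of $\supp\widetilde\mu_z$, we get
$$(1,\xi)\in{\mathcal T}(z)\qquad\text{for all }\xi\in\supp\mu_{t,x}.$$
It is therefore enough to show that the analytic set
$$A=\{z\in O:\ \exists(a,k)\in{\mathcal T}(z),\ (x,k)\in Z\}$$
is $m$-null.

Suppose that it is not. The measurable selection theorem of Jankov and von Neumann provides a Borel set $A'\subset A$ with $m(A')>0$, and a Borel unit field $X(z)=(a(z),k(z))\in{\mathcal T}(z)$ on $A'$ with $(x,k(z))\in Z$. Extend $X$ by $0$, and let $J=Xm+J^{\rm sing}$ be given by (a). We remove from $A'$ an $m$-null set which carries $J^{\rm sing}$. Then $|J|(A')>0$ and $dJ/d|J|=X$ on $A'$.

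By (b), some rectifiable subset of $A'$ has positive length and is tangent to $X$. Hence there is a $\CC^1$ curve in $\R^n$ which, for a set of parameters of positive measure, lies in $A'$ with velocity a nonzero multiple of $X$. Its projection on the $x$ variables contradicts \eqref{eq:thin}. This proves Proposition~\ref{prop:thin}.

\subsection{Examples}\label{sec:examples}

We justify Remark~\ref{rem:examples}. A blow-up of a sum is a sum of blow-ups, so $\Lambda_{V+V'}\subset\Lambda_V\cup\Lambda_{V'}$. This gives the vector space property. We shall use the following observation.
\begin{equation}\label{eq:obs}
\text{If $e\cdot\nabla U$ is constant for each blow-up $U$ at $x$, then }\Lambda_V(x)\subset e^\perp .
\end{equation}
Indeed, $(e\cdot k)\widehat U$ then vanishes for $k\neq0$. In particular $\Lambda_V(x)$ is empty where $V$ is $\CC^1$. This settles the third example, because $\dot\gamma=0$ almost everywhere on the preimage of a set of zero length.

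Let $V$ be given by \eqref{eq:conical} with $w,g,V_0\in\CC^1$. If $g(x)=0$ and $dg(x)e=0$, every blow-up at $x$ satisfies $e\cdot\nabla U=e\cdot\nabla V_0(x)$. So $\Lambda_V(x)$ is orthogonal to $\ker dg(x)$. On the other hand, $\dot\gamma\in\ker dg(\gamma)$ almost everywhere on $\{g\circ\gamma=0\}$. Hence $\Lambda_V$ is thin.

Finally, $V$ is path differentiable if, for every Lipschitz curve $\gamma$ and almost every $r$, one has $(V\circ\gamma)'(r)=v\cdot\dot\gamma(r)$ for all $v\in\partial V(\gamma(r))$. This holds for $\CC^1$ functions, for convex functions \cite{BP}, and for locally Lipschitz functions which are Whitney stratifiable, in particular semialgebraic \cite[Theorem 5.8]{DDKL}. By weak convergence and convexity, every blow-up at $x$ satisfies $\nabla U\in\partial V(x)$ almost everywhere. For a path differentiable function, \eqref{eq:obs} thus gives $\Lambda_V(\gamma(r))\subset\dot\gamma(r)^\perp$ for almost every $r$, and $\Lambda_V$ is thin.

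\section{Propagation of the measure}\label{sec:propagation}

We prove Theorem~\ref{theo:propagation} by means of the superposition principle \cite[Theorem 8.2.1]{AGS}. It states that a narrowly continuous curve of probability measures on a Euclidean space, which solves the continuity equation of a bounded Borel field on $[0,T]$, is the family of time marginals of a probability measure on the integral curves of that field. Our field is only locally bounded, so we first compactify the space, following an idea of \cite{ACF}.

\subsection{Compactification}

Let $y=(x,\tau,\xi)\in\R^{2d+1}$, and let $\nu_t$ be the lift of $\mu_t$ to the closed set $Y=\{\tau=-E(x,\xi)\}$. By Propositions~\ref{prop:transport} and~\ref{prop:thin}, $\nu_t$ solves the continuity equation of the field $b=(\xi,0,-F)$. This field is locally bounded in $y$, uniformly in $t$. Choose a smooth function $\kappa>0$ such that
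$$\big(\kappa(y)+|\nabla\kappa(y)|\big)(1+|y|)\Big(1+\sup_t|b(t,y)|\Big)\longrightarrow0\quad\text{as }|y|\to\infty .$$
The map $\Theta(y)=\kappa(y)(1,y)$ is a smooth embedding in $\R^{2d+2}\setminus\{0\}$, and it tends to $0$ at infinity. With $M>\sup_t\nu_t(\R^{2d+1})$, set
$$\overline\nu_t=\Theta_*\nu_t+\big(M-\nu_t(\R^{2d+1})\big)\delta_0 .$$
These measures have mass $M$, are narrowly continuous in $t$, and are carried by the compact set $\Theta(Y)\cup\{0\}$.

Let $\overline b$ be equal to $(d\Theta\,b)\circ\Theta^{-1}$ on the range of $\Theta$ and to $0$ elsewhere. This field is bounded, and $\overline\nu_t$ solves its continuity equation. To see this, take a test function $\varphi$ and put $a(t,y)=\varphi(t,\Theta(y))-\varphi(t,0)$. The functions $\partial_ta$, $b\cdot\nabla_ya$ and $|a||b|$ are bounded. After a cut-off in $y$ and a passage to the limit, $a$ can therefore be used in the equation for $\nu_t$.

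The superposition principle gives a measure $\overline\eta$ on the integral curves of $\overline b$, with marginals $\overline\nu_t$ for $t\in[0,T]$.

\subsection{End of the proof of Theorem~\ref{theo:propagation}}

Almost every curve lies in $\Theta(Y)\cup\{0\}$ at rational times, hence at all times. Consider such a curve, and a connected component $I$ of the set of times at which it is nonzero. On $I$ it is the image of an integral curve $(x_t,\tau_t,\xi_t)$ of $b$ contained in $Y$. Since $\tau_t$ is constant, so is $E(x_t,\xi_t)$.

By \eqref{eq:lower}, we get $|\dot x_t|=|\xi_t|\leq C'(1+|x_t|)$. Gronwall's lemma shows that $(x_t,\tau_t,\xi_t)$ is bounded on $I$. Thus $I$ is closed as well as open in $[0,T]$, and $I=[0,T]$. Almost every curve is therefore either identically zero or the image of a trajectory \eqref{eq:traj}. Discarding the zero curve, we obtain $\eta$.

Under the uniqueness assumption, the conditional measure of $\eta$ given the initial point $(x,\xi)$ is, for $\mu_0$-almost every $(x,\xi)$, the Dirac mass at $t\mapsto\Phi^t(x,\xi)$. Hence $\Phi^t$ is $\mu_0$-measurable and $\mu_t=(\Phi^t)_*\mu_0$. This limit does not depend on the subsequence, which ends the proof.

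\section{Reflection of the measure}\label{sec:counter}

We now prove Theorem~\ref{theo:counter}. Both potentials are made of disjoint gratings which accumulate on a curve, each being tuned to one value of $\eps$. This way of building rough coefficients is familiar; see for instance \cite{CZ}. The limit dynamics is the coupled mode system of fiber optics (see \cite{GSW}):
\begin{equation}\label{eq:dirac}
i(\partial_t\pm\partial_r)a_\pm=\beta(r)\,a_\mp,\qquad a_+(0)=a_0\in\CC_0^\infty(\R),\quad a_-(0)=0 .
\end{equation}
For real $\beta\in L^\infty$, this system has a unique solution in $\CC(\R;L^2)$. It propagates with speed at most $1$, and it is smooth if $\beta$ is smooth. By Duhamel's formula,
\begin{equation}\label{eq:birth}
a_-(t)=-it\beta a_0+o(t)\quad\text{in }L^2(\R).
\end{equation}

\subsection{Below the Sobolev threshold}

We place each grating in a waveguide of width $\eps^{2/3}$, the scale of the examples of Smith and Sogge \cite{SS}. Write $x=(r,x')\in\R\times\R^{d-1}$.

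Choose a real $U\in\CC_0^\infty(\R^{d-1})$, supported in the unit ball, such that $A=-\frac12\Delta_y+U(y)$ has a negative eigenvalue. The lowest eigenvalue $\lambda$ is simple and isolated. Let $\phi$ be a real normalized eigenfunction, and set
$$\beta=\int U\phi^2\,dy=\lambda-\tfrac12\|\nabla\phi\|_{L^2}^2<0 .$$
Since $(\beta-U)\phi$ is orthogonal to $\phi$, there is $\phi_1\in H^2$ with $(A-\lambda)\phi_1=(\beta-U)\phi$. Both $\phi$ and $\phi_1$ are Schwartz functions, by elliptic regularity and because $(-\frac12\Delta-\lambda)^{-1}$ preserves the Schwartz class.

Let $e\in\R^{d-1}$ be a unit vector. With $\eps_j=8^{-j}$ and $h_j=4^{-j}=\eps_j^{2/3}$, define
$$V=\sum_{j\geq3}G_j,\qquad G_j(x)=\Big(h_j+2\eps_j\cos\frac{2r}{\eps_j}\Big)\,U\Big(\frac{x'-2^{-j}e}{h_j}\Big).$$
The $G_j$ have disjoint supports and uniformly bounded gradients. So $V$ is bounded and Lipschitz, and it is smooth for $x'\neq0$. It is also differentiable on $\{x'=0\}$, because $|V|\leq C|x'|^2$.

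For $\theta\in\CC_0^\infty(\R^d)$ and every integer $l\geq1$, we have $\|\theta G_j\|_{W^{l,p}}\leq C\eps_j^{1-l}h_j^{(d-1)/p}$. By interpolation,
$$\|\theta G_j\|_{W^{1+s,p}}\leq C\eps_j^{\sigma_d/p-s}.$$
This is summable when $sp<\sigma_d$, so $V$ has the required regularity.

\medskip

Fix $j$ and write $\eps=\eps_j$, $h=h_j$ and $y=(x'-2^{-j}e)/h$. For $l\in\Z$, set
$$w_l=h^{-(d-1)/2}\exp\Big(\frac i\eps\big(lr-t(\tfrac12+\lambda h)\big)\Big).$$
Let $P_j$ be the operator $P$ with $G_j$ in place of $V$. Since $\eps^2/h^2=h$, for $b=b(t,r,y)$ we have
\begin{align*}
P_j(w_lb)={}&w_l\Big(\frac{l^2-1}{2}+h(A-\lambda)-i\eps(\partial_t+l\partial_r)-\frac{\eps^2}{2}\partial_r^2\Big)b\\
&+\eps\,(w_{l+2}+w_{l-2})\,Ub .
\end{align*}
Let $a_\pm$ solve \eqref{eq:dirac} with the constant $\beta$ and $a_0\neq0$, and put
$$\Psi=\sum_\pm\Big(w_{\pm1}\Big(a_\pm\phi+\frac\eps h\,a_\mp\phi_1\Big)-\frac\eps4\,w_{\pm3}\,a_\pm U\phi\Big).$$
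In $P_j\Psi$, the terms larger than $\eps$ vanish because $(A-\lambda)\phi=0$. The coefficient of $\eps w_{\pm1}$ is
$$-i(\partial_t\pm\partial_r)a_\pm\,\phi+a_\mp(A-\lambda)\phi_1+a_\mp U\phi=0,$$
and the coefficient of $\eps w_{\pm3}$ is $-a_\pm U\phi+a_\pm U\phi=0$. The remaining terms are ${\mathcal O}(\eps^2/h+\eps h)={\mathcal O}(\eps^{4/3})$ in $L^2(\R^d)$, locally uniformly in $t$. Moreover, $V-G_j$ is supported in $\{|y|\geq\eps^{-1/3}/4\}$, so that $(V-G_j)\Psi={\mathcal O}(\eps^\infty)$ in $L^2$.

By Duhamel's formula, the solution of \eqref{eq:schro} with datum $\Psi(0)$ satisfies
$$\psi^\eps(t)=\sum_\pm w_{\pm1}\,a_\pm(t,r)\,\phi(y)+{\mathcal O}(\eps^{1/3})\quad\text{in }L^2(\R^d).$$
Its Wigner measure along $(\eps_j)$ is
$$\mu_t=\sum_\pm|a_\pm(t,r)|^2dr\otimes\delta_0(x')\otimes\delta_{(\pm1,0)}(\xi).$$
By \eqref{eq:birth}, the sequence is reflected. This proves (i).

\subsection{Gratings along a curve}

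We may assume that $0$ is a density point of $K$, and we may replace $K$ by its intersection with a small closed interval around $0$.

\smallskip

{\it The phase.} Let $e_1,\dots,e_{d-1}$ be a basis of $\dot\gamma(0)^\perp$. Near $\gamma(0)$, define
$$S\Big(\gamma(r)+\sum_iy_ie_i\Big)=r+\sum_ie_i\cdot\big(\gamma(r+y_i)-\gamma(r)\big).$$
Then $S$ is $\CC^2$ and $\nabla S(\gamma(r))=\dot\gamma(r)$ for small $r$. We extend $S$ from a smaller neighborhood to a compactly supported $\CC^2$ function, and set
$$V_0=-\tfrac12|\nabla S|^2\in\CC^1,\qquad{\mathcal L}=\nabla S\cdot\nabla+\tfrac12\Delta S .$$
Let $X(r,y)$ be the flow of $\nabla S$ at time $r$, starting from $\gamma(0)+\sum_iy_ie_i$. For $r_0$ small, $X$ is a $\CC^1$ diffeomorphism from $\{|r|<r_0,\ |y|<r_0\}$ onto an open set where $|\nabla S|\geq1/2$, and $X(r,0)=\gamma(r)$. The modulus $J$ of its Jacobian satisfies $\partial_rJ=(\Delta S\circ X)J$. Hence the isometry $A\mapsto J^{1/2}A\circ X$ turns ${\mathcal L}$ into $\partial_r$.

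\smallskip

{\it The potential.} We take $K\subset[-r_0/2,r_0/2]$. Choose $\beta_j\in\CC_0^\infty((-r_0,r_0);[0,1])$ equal to $1$ on $K$, with supports shrinking to $K$. Choose $\chi_j\in\CC_0^\infty(\{0<|y|<r_0\};[0,1])$ with disjoint supports tending to $0$, each equal to $1$ on some open ball $B_j$. Define $b_j\in\CC^1_0(\R^d)$ by $b_j\circ X=\beta_j(r)\chi_j(y)$, and set
$$V=V_0+\sum_j2\eps_j\,b_j\cos\frac{2S}{\eps_j}.$$
The decreasing sequence $\eps_j\to0$ will be chosen below, with $\eps_j\|\nabla b_j\|_\infty\leq1/j$.

The potential $V$ is bounded and Lipschitz, and it is $\CC^1$ outside $\gamma(K)$. Let $x\in\gamma(K)$ and $e\perp\nabla S(x)$. Then $e\cdot\nabla V(x')\to e\cdot\nabla V_0(x)$ as $x'\to x$ outside the arc. By \eqref{eq:obs}, $\Lambda_V(x)\subset\R\nabla S(x)$, as required.

\smallskip

{\it The solutions.} Take $a_0\in\CC_0^\infty((-r_0/2,r_0/2))$ with ${\bf 1}_Ka_0\neq0$, and $T<r_0/2$. Let $a^j_\pm$ and $a_\pm$ solve \eqref{eq:dirac} with $\beta=\beta_j$ and $\beta={\bf 1}_K$ respectively. By Duhamel's formula and dominated convergence, $a_\pm^j\to a_\pm$ in $\CC([0,T];L^2)$.

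Let $\phi_j\in\CC_0^\infty(B_j)$ be normalized in $L^2$. The functions defined by $A^j_\pm\circ X=J^{-1/2}a^j_\pm\phi_j$ solve
$$i(\partial_t\pm{\mathcal L})A^j_\pm=b_jA^j_\mp .$$
For $t\in[0,T]$ they are supported in a compact subset of the tube $X((-r_0,r_0)\times B_j)$, where $b_{j'}=0$ for $j'\neq j$.

We mollify them in $x$. By Friedrichs' lemma, we obtain smooth functions $\widetilde A_\pm^j$, compactly supported in the same tube, which are within $1/j$ of $A^j_\pm$ and solve the same system up to an error at most $1/j$. Here and below, the norm is that of $\CC([0,T];L^2)$. We also choose smooth functions $C^j_\pm$, compactly supported in the tube, such that $\|4|\nabla S|^2C_\pm^j+b_j\widetilde A^j_\pm\|\leq1/j$. None of these choices depends on $\eps_j$. Put
$$\Psi_j=\sum_\pm\Big(\widetilde A^j_\pm\,\e^{\pm iS/\eps_j}+\eps_j\,C^j_\pm\,\e^{\pm3iS/\eps_j}\Big).$$
For a smooth amplitude $A$, we have
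\begin{multline*}
\Big(\eps D_t-\frac{\eps^2}{2}\Delta+V_0\Big)\big(A\,\e^{ilS/\eps}\big)\\
=\e^{ilS/\eps}\Big(\frac{l^2-1}{2}|\nabla S|^2-i\eps(\partial_t+l{\mathcal L})-\frac{\eps^2}{2}\Delta\Big)A .
\end{multline*}
It follows that $\|P\Psi_j\|\leq4\eps_j/j+c_j\eps_j^2$ for $\eps=\eps_j$, where $c_j$ does not depend on $\eps_j$. We choose $\eps_j$ so small that
$$\eps_j\Big(1+c_j+\|\nabla b_j\|_\infty+\sum_\pm\big(\|\nabla\widetilde A^j_\pm\|+\|C^j_\pm\|\big)\Big)\leq\frac1j .$$

The solution of \eqref{eq:schro} with datum $\Psi_j(0)$ is then equal to $\sum_\pm\widetilde A^j_\pm\e^{\pm iS/\eps_j}+o(1)$ on $[0,T]$. Moreover, $(\eps_jD_x\mp\nabla S)(\widetilde A^j_\pm\e^{\pm iS/\eps_j})\to0$ in $L^2$, and $|\widetilde A^j_\pm(t)|^2dx$ converges weakly to $\gamma_*(|a_\pm(t)|^2dr)$. The two terms thus have Wigner measures with disjoint supports, and
$$\mu_t=\sum_\pm(\gamma,\pm\dot\gamma)_*\big(|a_\pm(t,r)|^2dr\big),\qquad t\in[0,T].$$
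By \eqref{eq:birth}, the sequence is reflected if $T$ is small. This proves (ii) and completes the proof of Theorem~\ref{theo:counter}.

\end{document}
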